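\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\bx}{\mathbf X}
\newcommand{\be}{\mathbf E}
\newcommand{\ko}{\mathcal O}
\newcommand{\kn}{\mathcal N}
\newcommand{\kl}{\mathcal L}
\newcommand{\ka}{\mathcal A}
\newcommand{\kb}{\mathcal B}
\newcommand{\cy}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!/}
\newcommand{\sub}[2]{\par\medskip\noindent\textbf{#1. #2}\ }

\begin{document}

\title[Bubble trees on K\"ahler surfaces]{Bubble tree compactification on K\"ahler surfaces and the Kobayashi--Hitchin correspondence for trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify the moduli space of stable vector bundles of any rank on any compact K\"ahler surface, algebraic or not, by bundles on trees of surfaces that are trivial on the double lines. The result is a compact complex space corepresenting its moduli functor. On every compact complex surface we show that the moduli space of such bundles with stable root is homeomorphic to the space of bubble trees of anti-self-dual connections with irreducible root. Examples show that neither the K\"ahler hypothesis in the first result nor irreducibility in the second can be dropped.
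\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we compactify moduli spaces of stable bundles on compact K\"ahler surfaces by vector bundles on trees of surfaces, and we compare the result with the bubble trees of gauge theory. The rank, the Chern classes and the K\"ahler class are arbitrary. We end with two examples that mark the limits of the results.

A sequence of anti-self-dual (ASD) connections may concentrate its curvature at points. The Donaldson--Uhlenbeck compactification $U_n$ records these points with multiplicities. The finer compactification of Taubes \cite{Ta} and Feehan \cite{Fe} records instantons on trees of $4$-spheres. For projective surfaces Jun Li \cite{Li} made the first space algebraic, and Markushevich, Tikhomirov and Trautmann \cite{MTT} asked for an algebraic version of the second.

They replaced the spheres by planes and announced, with sketches of proofs, a separated moduli space of rank $2$ bundles on such trees over a projective surface \cite[Theorem 7.2]{MTT}. It is proper for $\PP_2$ \cite[Theorem 7.3]{MTT}, and they conjectured that a proper moduli space always exists \cite[Conjecture 7.4]{MTT}. Their bundles can be non-trivial on the double lines, and then they do not come from connections on spheres. They left the removal of this defect as a problem.

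We admit only bundles that are trivial on the double lines, and prove two theorems.
\begin{itemize}
\item On \emph{every compact complex surface} with a Gauduchon metric, the tree bundles with stable root have a Hausdorff moduli space $M_n^*$. Pulling back connections is a \emph{homeomorphism} from the space of instanton trees with irreducible root onto $M_n^*$. This space is compact if $U_n$ contains no reducible connection (Theorem 7.1).
\item On \emph{every compact K\"ahler surface}, with no further hypothesis, the semistable tree bundles have a \emph{compact} moduli space $M_n\supset M_n^*$ (Theorem 7.3). It is projective if the K\"ahler class is ample (Corollary 7.4).
\end{itemize}

The scope of these statements is as follows. We use slope stability, and triviality on the double lines replaces the admissibility conditions of \cite{MTT}. Thus we prove the conjecture, extended to K\"ahler surfaces, for our functor, and we make no claim about theirs. Our spaces map to $U_n$; we construct no map to the Gieseker--Maruyama space. Our instanton trees include the gluing isometries at the nodes, and each bubble is taken modulo translations and \emph{complex} dilations.

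Here is some related work. Trautmann \cite{Tr} studied $c_2=2$ on $\PP_2$ further. X.~Chen \cite{C2} produced bubbles trivial at infinity for certain rank $2$ degenerations. Buchdahl \cite{B2} and Timofeeva \cite{Ti} compactify by bundles on other modifications of the surface. B.~Chen \cite{C1} studied smooth structures on spaces of instanton trees by gluing theory. Zhou \cite{Zh} recently placed Uhlenbeck convergent sequences on K\"ahler surfaces in flat families of torsion free sheaves; 4.2 and 5.3(2) below are analogues for bundles on degenerating surfaces. Our proof also gives $U_n$ a complex structure in the K\"ahler case, a question discussed in \cite{BTT,Zh}. We borrow the decay argument on necks from \cite{DK}, the jumping divisors from \cite{BFG}, and the idea of a quotient after blowing up from \cite{Ki}. Describing stability near a polystable bundle by its automorphism group is also a known idea, see \cite{BS}.

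Throughout, $S$ is a compact connected complex surface with a Gauduchon form $\omega$. We fix integers $r\ge2$ and $n$, and a Hermitian holomorphic line bundle $\kn$. Stability means slope stability for $\omega$, and $\mu=\deg\kn/r$. The space to be compactified is the moduli space $M^s$ of stable bundles of rank $r$ with determinant $\kn$ and $c_2=n$. Complex spaces may be non-reduced, and stacks are analytic.

\section{Trees of surfaces}

\sub{2.1}{Trees of surfaces.}
Let $T$ be a finite tree with root $\alpha$, and write $a^-$ for the predecessor of $a\ne\alpha$. Put $P_\alpha=S$. For $a\ne\alpha$ let $P_a$ be a plane with a line $l_a$, and choose distinct \emph{attaching points} $x_a\in P_{a^-}$, off $l_{a^-}$. Let $S_a$ be the blowup of $P_a$ at the attaching points on it. Gluing each $l_a$ to the exceptional line over $x_a$ gives a tree of surfaces $X=\bigcup S_a$ with a contraction $\sigma:X\to S$. Isomorphisms of trees are taken over $S$. The $S_a$ with $a\ne\alpha$ are the \emph{bubbles}, $\bigcup_{b\ge a}S_b$ is the \emph{branch} at $a$, and $X^\circ$ is the smooth locus.

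\emph{Coordinates} on $X$ consist of a chart $z_\alpha$ around each attaching point in $S$ and affine coordinates $z_a$ on $P_a\smallsetminus l_a$, such that the gluings match equal directions. Given the charts, $z_a$ is unique up to a homothety $z\mapsto\lambda z+c$ with $\lambda\in\C^*$.

\sub{2.2}{Standard families.}
Fix coordinates on $X$. Let $B$ be a small polydisc with coordinates $(p_a,t_a)\in\C^2\times\C$, $a\ne\alpha$, whose centre $0$ is the point $(x_a,0)_a$. Starting from $S\times B$ and going up the tree, blow up $\{z_{a^-}=p_a,\ t_a=0\}$ and define $z_a$ by
\[
z_{a^-}=p_a+t_az_a .
\]
This gives the \emph{standard family} $\bx\to B$, with fibres $X_b$ and $X_0=X$. We shrink $B$ freely. The maps $\sigma$ on the root and $z_a$ on the bubbles identify each compact subset of $X^\circ$ with a subset of $X_b$ for small $b$.

Put $\varrho_a=\max(|z_{a^-}-p_a|,|z_a|^{-1})$, and call $N_a(\eps)=\{\varrho_a<\eps\}$ a \emph{neck}. It meets $X_b$ in a spherical shell if $t_a\ne0$, and in two infinite shells joined by a double line if $t_a=0$. We view shells as parts of the cylinder $\mathbb R\times S^3$ and call the lines $\mathbb R\times\{pt\}$ \emph{rays}. For $t_a=0$ the rays are continued through the double line.

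\sub{2.3}{Fulton--MacPherson spaces.}
A \emph{family of trees} is a family, with a map to $S$, that is locally induced from the universal family $S[m]^+\to S[m]$ of \cite{FM}. A \emph{marking} of $X$ is a tuple of distinct points of $X^\circ$. It is \emph{stable} if each bubble has at least two marked or attaching points. We use the following facts from \cite{FM} and \cite[\S2]{KKO}. The constructions are local on $S$, so they do not require $S$ to be algebraic.
\begin{itemize}
\item[(a)] $S[m]$ is compact and is the fine moduli space of stably $m$-marked trees. These spaces are smooth charts of the stack of trees.
\item[(b)] Forgetting marks gives maps $S[m]\to S[m']$ and contractions $S[m]^+\to S[m']^+$. A bubble survives if it has at least two points that are retained marks or attaching points of branches with retained marks. The other bubbles go to points or double lines.
\item[(c)] Standard families are families of trees. Near any point, a family of trees is induced from the standard family of its fibre, for any choice of coordinates. Indeed, $S[m]^+$ is obtained by blowing up the marked sections over the boundary divisors, as in 2.2.
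\end{itemize}

\sub{2.4}{Boxes.}
A \emph{box} is an open set $Q(\lambda)\subset\bx$ with fibres
\[
\{|w|,|u|<\lambda\}\qquad\text{or}\qquad\{|w|,|u|,|v|<\lambda,\ uv=t\}.
\]
Points of $X^\circ$ lie in boxes of the first kind. Near a point of $l_a$, rotate the coordinates, write $z_{a^-}-p_a=u(1,w)$ and $z_a=(1,w)/v$, and rescale $w,u,v$ to get a box of the second kind. Our boxes are so small that $Q(7)$ is defined. Put $\zeta=\log u$ and $\varrho=\max(|u|,|v|)$. For $t=0$ use $\zeta=\log v$ on the component $u=0$. A box of the first kind is treated as the component $v=0$.

Let $b_i\to0$. Functions $f_i$ on open parts of $X_{b_i}$ \emph{converge} to $f$ if $f_i(x_i)\to f(x)$ whenever $x_i\to x$. Montel's theorem holds in this sense, because a bounded holomorphic function on a fibre of a box is a sum $f'(w,u)+f''(w,v)$ with locally uniform bounds.

\sub{2.5}{Lemma.}
\emph{Let $\lambda'<\lambda$ and $0<\delta<1$. There are $\eta_0,C>0$, independent of $t$, with the following property. Let $\bar\partial+\beta$, $\beta=\beta_1d\bar\zeta+\beta_2d\bar w$, be an integrable smooth matrix operator on the smooth locus of a fibre of $Q(\lambda)$. Suppose that $\beta_2$ is continuous on the whole fibre and}
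\[
|\beta_1|+|\partial_{\bar w}\beta_1|\le\eta\varrho^\delta,\qquad|\beta_2|\le\eta\le\eta_0 .
\]
\emph{Then $\bar\partial f+\beta f=0$ has a continuous solution on the fibre of $Q(\lambda')$ with $|f-1|\le C\eta$. For fixed $w$, its oscillation on $\{\varrho\le\eps\}$ is at most $C\eps^\delta$.}

\begin{proof}
We follow the classical proof of the Koszul--Malgrange theorem. Let $s=\operatorname{Re}\zeta$. On $\C/2\pi i\mathbb Z$ the operator $\partial_{\bar\zeta}$ has the fundamental solution $\frac1{2\pi}\coth(\zeta/2)=\frac1{2\pi}\operatorname{sgn}s+K$, where $e^{\delta|s|}K\in L^1$. So it has the right inverse
\[
\mathsf P\phi=K*\phi+2\int_{s_0}^s\langle\phi\rangle .
\]
Here $\langle\phi\rangle$ is the circle average and $s_0=\frac12\log|t|\in[-\infty,\infty)$. This operator is bounded for the norm $\sup\varrho^{-\delta}|\phi|$, uniformly in $t$.

Let $\chi(u,v)$ be a cutoff equal to $1$ for $\varrho\le\lambda'$. Solve $f'=1-\mathsf P(\chi\beta_1f')$ by a Neumann series. Since $\mathsf P$ commutes with $\partial_{\bar w}$, both $f'-1$ and $\partial_{\bar w}f'$ are $O(\eta\varrho^\delta)$. For $\varrho<\lambda'$ the gauge transformation $f'$ turns $\beta$ into $\beta'd\bar w$, with $\beta'$ continuous and $O(\eta)$. By integrability $\beta'$ is holomorphic in $(u,v)$.

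A second Neumann series, with the Cauchy transform in $w$, solves $\partial_{\bar w}f''+\beta'f''=0$ with $f''=1+O(\eta)$ holomorphic in $(u,v)$. By 2.4 its oscillation on $\{\varrho\le\eps\}$ is $O(\eps)$. Take $f=f'f''$.
\end{proof}

\sub{2.6}{Corollary.}
\emph{Fix finitely many open sets $W_k\subset\bx$ covering the closure of $Q(4)\cap X$. For small $b$ and $\eta$, let a bundle have holomorphic frames $e_k$ on $W_k\cap X_b$ whose transition matrices are within $\eta$ of $1$. Then it has a holomorphic frame $e$ on $Q(3)\cap X_b$ with $e=e_k(1+O(\eta))$ for all $k$, uniformly in $b$.}

\begin{proof}
Take a smooth partition of unity $\chi_k$ on $\bx$. The derivatives $\partial_{\bar\zeta}\chi_k$ and $\partial_{\bar w}\partial_{\bar\zeta}\chi_k$ are $O(\varrho)$. So 2.5 applies to the operator $\bar\partial$ written in the frame $\sum\chi_ke_k$.
\end{proof}

\section{Tree-like bundles and instanton trees}

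\sub{3.1}{Definition.}
Let $E$ be a bundle of rank $r$ on $X$, trivial on all double lines, with an isomorphism $\det E\simeq\sigma^*\kn$. Then $E|S_a$ is the pullback of a bundle $E_a$ on $P_a$. We call $n_a=c_2(E_a)$ its \emph{charge}. We call $E$ a \emph{tree bundle} if $\sum n_a=n$ and
\begin{equation}\label{stab}
\text{every bubble with $n_a=0$ has at least two attaching points.}
\end{equation}
Its \emph{root} is $E_\alpha$, and its \emph{cycle} is $\cy(E)=\sum_{a\ne\alpha}n_a\,\sigma(S_a)$.

A bundle $F$ on $\PP_2$ that is trivial on a line has $H^0(F(-1))=H^2(F(-1))=0$ and $h^1(F(-1))=c_2(F)$. It is trivial if $c_2(F)=0$. The kernel of $E\to E|S_\alpha$ is filtered by the sheaves $(E|S_a)(-l_a)$. Hence:
\begin{itemize}
\item[(a)] a section of any bundle trivial on the double lines is determined by its restriction to $S_\alpha$;
\item[(b)] there is a triangle $\mathcal Q[-1]\to R\sigma_*E\to E_\alpha$, where $\mathcal Q$ is a sheaf of finite length with cycle $\cy(E)$.
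\end{itemize}

\sub{3.2}{Definition.}
Collapsing the double lines turns $X$ into $S$ with trees of spheres $\Sigma_a=P_a/l_a$ attached. The matrix of $\omega$ at $\sigma(S_a)$, read in the coordinate $z_a$, gives $\Sigma_a$ a round conformal structure. An \emph{instanton tree} $A$ on $X$ consists of:
\begin{itemize}
\item a unitary connection of rank $r$ on $S$ with ASD trace-free curvature, whose determinant is identified with the Chern connection of $\kn$;
\item an ASD unitary connection of rank $r$ on each $\Sigma_a$;
\item an isometry between the two fibres at each node.
\end{itemize}
The second Chern numbers $n_a$ must have sum $n$ and satisfy \eqref{stab}. If \eqref{stab} is dropped, $A$ is \emph{prestable}. Let $I_n$ be the set of isomorphism classes of pairs $(X,A)$, and $I_n^*$ the subset where the root connection is irreducible.

The \emph{energy} is the measure $\frac1{8\pi^2}|F^0_A|^2\,dvol$ defined by the trace-free curvature. Its mass is $n-\frac{r-1}{2r}c_1(\kn)^2$. Over a chart of $S$ we always twist by an $r$-th root of $\kn^{-1}$, so that all connections there are ASD with group $SU(r)$.

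\sub{3.3}{The correspondence on points.}
The maps $S_a\to\Sigma_a$ are smooth, and the pulled back connections are integrable. So $A$ defines a tree bundle $E(A)$ with a continuous Hermitian metric. We use two known theorems.

First, a bundle on $S$ with determinant $\kn$ carries a metric as in 3.2 if and only if it is polystable. The connection is irreducible if and only if the bundle is stable, and then the metric is unique \cite{B1,LT}. Second, pullback is a bijection from instantons on $S^4$ framed at infinity to bundles on $\PP_2$ framed along the line at infinity \cite{Do}.

A metric on the fibre at $x_a$ specifies the unitary framings of $E_a|l_a$. By induction along the tree, a tree bundle together with such a metric on its root comes from exactly one instanton tree. In particular, $I_n^*$ is in bijection with the set of tree bundles with stable root.

The space $U_n$ consists of the pairs $(F,\cy)$, where $F$ is polystable of rank $r$ with determinant $\kn$, and $\cy$ is an effective cycle of degree $n-c_2(F)$. It is compact and metrizable \cite[\S4.4]{DK}. For a tree bundle with polystable root put $q(E)=(E_\alpha,\cy(E))$. This defines a surjection $q:I_n\to U_n$.

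\sub{3.4}{Definition} (Convergence).
In a standard family let $b_i\to0$, and let $A_i$ and $A$ be prestable instanton trees on $X_{b_i}$ and $X$. We write $A_i\to A$ if there are bundle isometries $\psi_i$ of determinant one, over an exhaustion of $X^\circ$, such that:
\begin{itemize}
\item[(i)] $\psi_i^*A_i\to A$ in $C^\infty_{loc}(X^\circ)$;
\item[(ii)] for small $\eps$, the parallel transport of $A_i$ along the rays of $N_a(\eps)$ tends uniformly to the identity matrix.
\end{itemize}
In (ii) the bundle of $A$ is trivialized by transport along rays from the node, and $\psi_i$ carries this frame to the two boundary spheres in $X_{b_i}$.

A subset of $I_n$ is \emph{closed} if it is closed under such limits. Since the total energies agree, (i) implies that the energy measures converge. So $q:I_n\to U_n$ is continuous.

\section{Families of tree-like bundles}

\sub{4.1}{The moduli stack.}
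Vector bundles on the fibres of a proper flat family form an Artin stack: the Isom functors are representable and there are smooth charts. Indeed, a bundle $E$ amounts to the space $\PP(E\oplus\ko)$ with its projection, hyperplane at infinity and zero section. Compact complex spaces have versal deformations \cite{Dou,Gr}, versality is open \cite{Bi}, and the other data are parametrized by relative Douady spaces \cite{Po}.

Triviality on the double lines is an open condition. Charges add when components merge, so \eqref{stab} is open too. By 2.3, tree bundles therefore form an Artin stack $\T_n$.

The fibrewise sections of a bundle on a family of trees form a linear space over the base. Locally, evaluation at finitely many points embeds this space as a closed subspace of a vector bundle. Hence sections that converge in the sense of 2.4 converge in this space.

The next statement takes the place of the Hilbert scheme.

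\sub{4.2}{Proposition.}
\emph{Let $E_i$ and $E$ be tree bundles on $X_{b_i}$ and $X$, with $b_i\to0$. Suppose that on finitely many open sets of $\bx$ covering $X$ they have holomorphic frames whose transition matrices and determinants converge. Then for large $i$ they are the fibres at points $y_i\to y$ of a family of tree bundles over a complex space $Y\to B$. The point $y_i$ lies over $b_i$, and the given frames converge in this family.}

\begin{proof}
By the last remark in 4.1 we may ignore determinants. Let $\be$, over $(R,0)\to(B,0)$, be a smooth chart at $E$ of the stack of bundles on the fibres of $\bx$. Embed $R$ in $W=B\times\Delta^N$. Let $f=(f_\nu)$ be a minimal system of generators of its ideal at $0$.

Choose boxes with $X\subset\bigcup Q_j(1)$, so small that $Q_j(7)$ lies in one of the given sets. Extend the given frames of $E$ to frames of $\be$ over $Q_j(6)$. By Cartan's Theorem B, the transition matrices extend to holomorphic matrices $H_{jk}(\rho)$, $\rho\in W$, with $H_{jj}=1$ and
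\begin{equation}\label{defect}
H_{jk}H_{kl}-H_{jl}=\textstyle\sum_\nu f_\nu K^\nu_{jkl}.
\end{equation}
Consider a point $\rho\in W$ over $b$, and a bundle on $X_b$ with frames $e_j$ on $Q_j(3)\cap X_b$. Write $e_k=e_jg_{jk}$, and define the \emph{error}
\[
d=|f(\rho)|+\max_{j,k}\sup|g_{jk}-H_{jk}(\rho)| .
\]

\emph{Claim. There is $C$ such that, for small $|\rho|$ and $d$, one can find $\rho'$ over $b$ and frames $e'_j$ on $Q_j(3)\cap X_b$ with error at most $d/2$, with $|\rho'-\rho|\le Cd$, and with $|e_j^{-1}e_j'-1|\le Cd$ on $Q_j(2)$.}

Otherwise take counterexamples for $C=i$ with $\rho_i\to0$ and $0<d_i\to0$. Along a subsequence, $(g_{jk}-H_{jk}(\rho_i))/d_i\to\xi_{jk}$ and $f(\rho_i)/d_i\to c$. The cocycle condition for $g$ and \eqref{defect} give, on $X$,
\[
\textstyle\sum c_\nu K^\nu_{jkl}+\xi_{jk}H_{kl}+H_{jk}\xi_{kl}-\xi_{jl}=0 .
\]
So $H+\epsilon\xi$ is a cocycle over the thickening $R'$ of $R$ with local ring
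\[
\ko_{W,0}[\epsilon]/(\epsilon^2,\ \mathfrak m\epsilon,\ f_\nu-c_\nu\epsilon).
\]
Here $\epsilon\ne0$, by the minimality of $f$. Since the chart is smooth, this bundle is induced by a retraction $R'\to R$ over $B$. The retraction has the form $\rho\mapsto\rho+\epsilon\tau$ with $\tau$ vertical. Thus there are holomorphic matrices $\gamma_j$ on $Q_j(3)\cap X$ with
\[
c+\partial_\tau f(0)=0,\qquad\xi_{jk}=\partial_\tau H_{jk}+\gamma_jH_{jk}-H_{jk}\gamma_k .
\]
Extend $\gamma_j$ to $Q_j(3)$. Put $\rho'_i=\rho_i+d_i\tau$ and $\hat e_j=e_j(1+d_i\gamma_j)$. The error is now $o(d_i)$, but only on the smaller boxes $Q_j(2)$.

To recover the larger boxes, fix $j$. By \eqref{defect}, the frames $\hat e_kH_{kj}(\rho_i')$ on $Q_j(5)\cap Q_k(2)$ have transition matrices $1+o(d_i)$. Corollary 2.6 gives a frame $e'_j$ on $Q_j(3)$ that agrees with each of them up to $1+o(d_i)$. By \eqref{defect} again, the $e'_j$ have error $o(d_i)$. This contradiction proves the claim.

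Now start with $E_i$ and $\rho=(b_i,0)$. The error $d$ tends to $0$ with $i$. Iterating the claim gives a point $y_i\in R$ within $2Cd$ of $\rho$. It also gives frames on the $Q_j(2)$, within $O(d)$ of the given ones, with transition matrices exactly $H_{jk}(y_i)$.
\end{proof}

We shall use the concavity of the complement of a ball in $\C^2$ in the following form:
\begin{equation}\label{concave}
\parbox{0.8\textwidth}{each point of the sphere lies in an arbitrarily small bidisc whose distinguished boundary misses the closed ball.}
\end{equation}
It suffices to make the bidisc very thin in the normal direction.

\sub{4.3}{Lemma.}
\emph{In a family of tree bundles let $y_i\to y$, with fibres $E_i$ and $E$, and let $E_\alpha$ be polystable. Let $F_i$ be saturated subsheaves of rank $k$ and slope $\ge\mu$ in the roots of the $E_i$. Then, along a subsequence and locally uniformly off $\cy(E)$, the $F_i$ are subbundles converging to a direct summand of $E_\alpha$. In particular, tree bundles with stable root form an open substack $\M_n^*\subset\T_n$.}

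\begin{proof}
Let $L_i=\det F_i$, with Pl\"ucker map $s_i:\sigma^*L_i\to\wedge^kE_i$ on the root component. Choose a smooth metric on the family of bundles, a Hermitian form $\vartheta$ on the standard family, and any metrics on the $L_i$. The Poincar\'e--Lelong inequality gives
\[
\Theta_i:=c_1(\sigma^*L_i)-dd^c\log|s_i|^2\le C\vartheta .
\]
The fibres have bounded volume. So the integral of the positive current $C\vartheta-\Theta_i$ against $\sigma^*\omega$ is at most $C'-\deg L_i\le C'-k\mu$. It follows that $\deg L_i$ is bounded. Pairing with closed forms shows that $c_1(L_i)\in H^2(S,\mathbb R)$ is bounded as well.

The degree is a proper function on $\operatorname{Pic}^0S$, because its kernel consists of unitary flat bundles. So we may assume that $L_i\to L$.

Normalize $s_i$ to have maximum $1$ outside small balls around the points of $\cy(E)$. By \eqref{concave} and the maximum principle, a bound outside a ball propagates across its boundary. So the $s_i$ are locally bounded off $\cy(E)$. By the theorems of Montel and Hartogs they subconverge to a non-zero decomposable map $s:L\to\wedge^kE_\alpha$.

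This map defines a saturated subsheaf $F$ with $\deg F\ge\deg L\ge k\mu$. As $E_\alpha$ is polystable, $F$ is a direct summand and $L=\det F$. Hence $s$ has no zeros, and the lemma follows.
\end{proof}

\section{Completeness and separatedness}

\sub{5.1}{Lemma} (Necks).
\emph{There are $\eps_0>0$ and $0<\delta<1$, depending only on the charts of $S$, with the following property. Let an instanton tree on $X_b$ have energy at most $\eps_0$ on $N_a(\eps)$, and let $|t_a|\le e^{-10}\eps^2$. Then it has an $SU(r)$-frame on $N_a(\eps/3)\cap X_b$, parallel along rays, in which the connection matrix and each of its derivatives are $O((\varrho_a/\eps)^\delta)$ in the cylinder metric. The bounds are uniform in $b$ and in the connection.}

\begin{proof}
On pieces of the cylinder of unit length, the conformal structures range in a $C^\infty$-precompact set. So, by Uhlenbeck's estimates, the curvature and its covariant derivatives on a cross-section are bounded by the square root of the energy within distance $1$. A connection on $S^3$ with small curvature has a gauge in which its matrix is bounded linearly by the curvature, and likewise for derivatives \cite[\S4.4]{DK}. Thus its Chern--Simons invariant is bounded by a multiple of the nearby energy.

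Let $e(m)$ be the energy at distance $\ge m$ from the two boundary spheres. Modulo integers it is a sum of Chern--Simons terms, and the integer is zero because all terms are small. Infinite ends contribute nothing. Therefore
\[
e(m+2)\le e(m+1)\le C\,(e(m)-e(m+2)),
\]
and the curvature decays exponentially with all its derivatives.

Take the above gauge on the middle cross-section, or a frame at the node if $t_a=0$. Extend it by parallel transport, and integrate the curvature bounds along the rays.
\end{proof}

\sub{5.2}{Lemma.}
\emph{Let $A_i$ be instanton trees on $X_{b_i}$, $b_i\to0$. Suppose that each point of $X^\circ$ and each double line has a neighbourhood in $\bx$ on which $A_i$ has energy at most $\eps_0$ for large $i$. Then a subsequence converges to a prestable instanton tree on $X$.}

\begin{proof}
We take $\eps_0$ below Uhlenbeck's constant. His compactness and removable singularity theorems \cite[\S4.4]{DK} give $\psi_i$ as in 3.4(i), with limits that extend to $S$ and to the $\Sigma_a$. By 5.1 no energy is lost in the necks, so the charges have sum $n$.

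Let $\tau_i$ be the frames of 5.1. On each half of a neck, $\psi_i^{-1}\tau_i$ subconverges to a frame $\tau$ that is parallel along rays and has connection matrix $O(\varrho_a^\delta)$. Compare $\tau$ with a frame transported from the node. The transition matrix is constant along rays, and its differential tends to zero at the node. So it is constant, and $\tau$ extends continuously to the node from each side. Condition 3.4(ii) says exactly that the gluing isometry matches these two values, and we define it in this way.
\end{proof}

\sub{5.3}{Completeness Theorem.}
\emph{(1) Every sequence in $I_n$ has a convergent subsequence.}

\emph{(2) If $A_i\to A$, then along a subsequence $E(A_i)$ and $E(A)$ are the fibres at points $y_i\to y$ of a family of tree bundles over some $Y\to B$. The point $y_i$ lies over $b_i$, and the Hermitian metrics converge over $X^\circ$.}

\begin{proof}
(1) This is a form of the compactness theorem of \cite{Ta,Fe}. We need it for sequences of trees, so we give a proof.

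\textbf{Step 1}: Marking. Fix a finite atlas of $S$ by coordinate cubes, each relatively compact in a larger chart. Let $(X_i,A_i)$ be given. Consider each cube, and each bubble over it with a corresponding coordinate $z_a$. Divide each of the four real axes by at least two points, so that every resulting slab has energy less than $\eps_0/16$. Mark the vertices of this grid, choosing it to miss the attaching points. The marking is stable, and its size can be bounded independently of $i$.

A product of four open intervals that contains no mark lies in one slab. A shell $\{r_1<|z-p|<r_2\}$, with $0\le r_1<r_2\le\infty$, is covered by eight such products inside $\{r_1/2<|z-p|<2r_2\}$. So if the larger shell lies in the coordinate domain and contains no mark, the smaller one has energy at most $\eps_0/2$. This statement is invariant under homotheties.

\textbf{Step 2}: A prestable limit. By 2.3(a), a subsequence of the marked trees converges to a marked tree $X'$. Give it coordinates using charts of our atlas. Small necks contain no marks. A small ball around a smooth point contains at most one, which we take as the centre of a shell with $r_1=0$. So 5.2 applies and gives a prestable limit $A'$.

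\textbf{Step 3}: Stabilization. Choose two new marks on each bubble of $X'$ of positive charge, extend them to the $X_i$, and forget the old marks. A bubble of $X_i$ of positive charge contains two new marks, so the new marking of $X_i$ is stable by \eqref{stab}. By 2.3(b), the $X_i$ now converge to a contraction $X$ of $X'$. It retains the bubbles that have positive charge or carry two branches of positive charge. The contracted components have no energy. So 5.2 applies again, and the new limit satisfies \eqref{stab}.

(2) The energy measures converge, so the hypothesis of 5.2 holds. Its proof and 3.4(ii) give frames $\tau_i$ on the necks, converging off the double lines to a continuous frame $\tau$ of $E(A)$.

On small boxes of the second kind, 5.1 and 2.5 give holomorphic frames $\tau_if_i$ with $|f_i-1|\le1/2$. By ellipticity the $f_i$ subconverge off the double line to some $f$. The frame $\tau f$ extends holomorphically to the line from either side, by Riemann's theorem. The two extensions agree by the oscillation estimate in 2.5. So $\tau f$ is a holomorphic frame of $E(A)$.

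On boxes of the first kind, apply 2.5 to the image under $\psi_i$ of a holomorphic frame of $E(A)$. All the resulting transition matrices and determinants are bounded and converge over $X^\circ$. By 2.4 they converge everywhere. Now apply 4.2.
\end{proof}

\sub{5.4}{Separatedness Theorem.}
\emph{In two families of tree bundles let $y_i\to y$ and $y_i'\to y'$, with limit fibres $(X,E)$ and $(X',E')$. Let $\phi_i$ be isomorphisms between the fibres at $y_i$ and $y_i'$.}

\emph{(1) If $E_\alpha$ and $E'_\alpha$ are polystable, then $q(E)=q(E')$.}

\emph{(2) Suppose that one root is stable and the other polystable, or that the $\phi_i$ are bounded over a non-empty open subset of $S$. Then a subsequence of the $\phi_i$ converges in the Isom space of the two families.}

\begin{proof}
\textbf{Step 1}: A common tree. Identify the two underlying surfaces $X_i$ by $\phi_i$. Choose markings $s$ of $X$ and $s'$ of $X'$ with two points on each bubble. Choose disjoint markings $s_i\to s$ and $s'_i\to s'$ of $X_i$. By 2.3, a subsequence of $(X_i,s_i,s'_i)$ converges to a marked tree $X''$. This happens in a family with contractions $c,c'$ to the two given families, and these are isomorphisms on $X_i$. The bundles $c^*E$ and $c'^*E'$ are trivial on the double lines of $X''$.

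Choose continuous metrics on the two families of bundles. On a polystable limit root, use a metric as in 3.3. By Montel's theorem we may assume that
\[
\wedge^k\phi_i\big/\sup|\wedge^k\phi_i|\ \longrightarrow\ \Psi_k:\wedge^kc^*E\to\wedge^kc'^*E',\qquad1\le k\le r .
\]
Each $\Psi_k$ is non-zero. By 3.1(a) it is non-zero on the root.

\textbf{Step 2}: Proof of (1). On $S$ the $\Psi_k$ are holomorphic sections of Hermite--Einstein bundles with Einstein factor zero. So they are parallel \cite{LT}. Let $\upsilon_i$ be the unitary factor in the polar decomposition of $\phi_i$. Any limit $\upsilon$ of the $\upsilon_i$ at a point of the root satisfies
\[
\Psi_k=\wedge^k\upsilon\circ|\Psi_k|\qquad\text{for all }k .
\]
These equations have only one unitary solution. Indeed, let $(v_j)$ be a limit of eigenbases of $|\phi_i|$, ordered by decreasing eigenvalues. Then $v_1\wedge\dots\wedge v_k$ lies in the image of $|\Psi_k|$. The quotient of two solutions fixes all these products, so it is both unipotent and unitary.

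Hence the $\upsilon_i$ converge on the root to a parallel isometry $\upsilon:E_\alpha\to E'_\alpha$.

Take a small ball around $x\in S$ and trivialize $E_\alpha$ on it. For large $i$ this determines a homotopy class of trivializations of the $i$-th bundle on the boundary sphere. The relative second Chern number over the ball is the multiplicity of $x$ in $\cy(E)$. The same holds for $E'$. On the sphere $\phi_i$ is homotopic to $\upsilon$, which extends over the ball. So $\cy(E)=\cy(E')$.

\textbf{Step 3}: Proof of (2). In both cases $\sup|\phi_i|$ is bounded. In the first case this is because $\Psi_1$ is invertible on the root while $\det\phi_i=1$. In the second it is because $\Psi_1$ does not vanish identically on the open set. So the $\phi_i$ subconverge to a map $c^*E\to c'^*E'$ of determinant one.

By \eqref{stab}, the bubbles that survive under $c$ are those that have positive charge for $c^*E$ or carry two branches of positive charge. The same holds for $c'$. Hence $c'=\iota c$ for an isomorphism $\iota:X\to X'$. In the second family, therefore, $s_i$ tends to the stable marking $\iota(s)$. By 2.3(a) the isomorphisms of surfaces converge to $\iota$. By 4.1 the isomorphisms of bundles converge too.
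\end{proof}

\sub{5.5}{Coarse spaces.}
Apply 5.4(2) to a constant sequence in $\M_n^*$. It shows that each automorphism group $\Gamma$ is a compact complex Lie group. This group maps to the affine group $\operatorname{Aut}(X/S)$, and by 3.1(a) the kernel consists of roots of unity. So $\Gamma$ is finite, and a semi-universal deformation $R$ is an \'etale chart on which $\Gamma$ acts.

By 5.4(2), after shrinking $R$, every isomorphism between its fibres comes from $\Gamma$. The quotients $R/\Gamma$ therefore glue to a complex space $M_n^*$ corepresenting $\M_n^*$. It is Hausdorff, again by 5.4(2). The same argument applies to the two stacks of framed objects in the next section, where the second hypothesis of 5.4(2) holds.

\section{The slice construction}

\sub{6.1}{A functorial line bundle.}
The charge of a branch stays constant as long as its lowest double line is not smoothed. On the base of a standard family, let $D_k$ be the sum of the divisors $\{t_a=0\}$ over the branches of charge $k$. The pullbacks of the $\ko(D_k)$ glue to line bundles on $\T_n$. We put
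\[
\kl=\ko\big(-\textstyle\sum m_kD_k\big),\qquad0<m_1\ll m_2\ll\cdots .
\]
Consider the stack of branches of charge $k$ attached at $0\in\C^2$, with their bundles, framed along the lowest line. Attaching them to the trivial bundle on $\PP_2$, we see from 5.5 that this stack has a Hausdorff coarse space $\Phi_k$.

\sub{6.2}{Lemma.}
\emph{The space $\Phi_k$ is compact and connected. For suitable $m_j$, depending only on $r$, a power of $\kl$ descends to an ample bundle on it.}

\begin{proof}
Attach a sequence of branches to the trivial Hermitian bundle on $\PP_2$, and apply 3.3 and 5.3. The limit has the same root and cycle. Its lowest line is not smoothed in $X_i$. Otherwise the root of $X_i$ would absorb bubbles of charge zero, and by \eqref{stab} it would have two attaching points. The framings are unitary for converging metrics, so they subconverge. Thus $\Phi_k$ is sequentially compact. It is a finite union of images of algebraic varieties, one for each tree with charges, so it is compact.

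The stack of branches is algebraic. Push the bundle forward to the lowest plane $P_a$. By 3.1(b) this gives a framed perverse coherent sheaf. Such sheaves form the quotient stack of the variety of ADHM data $[B_1,B_2]+ij=0$ by $GL_k$ \cite[Theorem 5.7]{BFG}. This variety is irreducible for $r\ge2$ \cite{JM}. The points of its affine quotient are the pairs of a framed bundle and a cycle in $\C^2$. Our branch gives $E_a$ together with the cycle of the branches attached to $P_a$.

Normalize $z_a$ by $\operatorname{tr}B_1=\operatorname{tr}B_2=0$. We obtain a point of an irreducible cone $\mathcal C$, graded by the dilations of $z_a$. By \eqref{stab} it is not the vertex. So there is a surjection $\Phi_k\to\operatorname{Proj}\C[\mathcal C]$.

Replacing $z_a$ by $\lambda z_a$ replaces $t_a$ by $t_a/\lambda$. Hence, for $h\in\C[\mathcal C]$ of degree $m$, the product $ht_a^m$ is a section of $\ko(-mD_k)$. So a power of $\ko(-D_k)$ is the pullback of an ample bundle.

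Each fibre is the image, under a finite map, of a product of spaces $\Phi_j$ with $j<k$. By induction the fibres are connected and $-\sum_{j<k}m_jD_j$ is ample on them. It remains to take $m_k$ large.
\end{proof}

\sub{6.3}{A covering.}
For the rest of this section fix $(E_0,\cy)\in U_n$, and assume that \emph{$\omega$ is K\"ahler or $E_0$ is stable}. Write $E_0=\bigoplus F_p\otimes\C^{d_p}$ with distinct stable $F_p$. Put $\Lambda=\operatorname{End}E_0$, $G=\Lambda^\times/\C^*$ and $k=\deg\cy$.

Choose disjoint coordinate balls of radius $3\eps$ centred at the points of $\cy$, and trivialize the $F_p$ on them. Let $S'$ be the complement of the concentric open balls of radius $\eps/4$. In each ball take $k+1$ unitary coordinate systems $(z_1,z_2)$ with pairwise non-proportional $z_1$, and form the \emph{special sets}
\[
\{|z_1|<\eps,\ \eps<|z_2|<2\eps\}.
\]
By \eqref{concave} we can add small bidiscs to obtain a finite covering $(V_j)$ of $S'$ with two properties. The closures $\overline V_j$ miss $\cy$, and the distinguished boundaries $T_j$ lie in the interior of $S'$. Put $\Omega=\bigcup V_j$, and let $\chi_j\in C_c^\infty(V_j)$ be a partition of unity on $S'$. For a bundle on $S$, sections over $\Omega$ extend to $S$ by Hartogs' theorem. Subbundles over $\Omega$ extend to saturated subsheaves by Levi's theorem.

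Let $\ka_j$ be the Banach algebra of holomorphic functions on $V_j$ whose Laurent series converge absolutely on $\overline V_j$. Let $W(T_j)$ be the algebra of absolutely convergent Fourier series on $T_j$. Selecting Fourier coefficients gives a bounded left inverse $\Pi_j$ of the restriction $\ka_j\to W(T_j)$.

Let $\kb_{jl}$ be the Banach algebra of bounded continuous functions on $\overline V_j\cap V_l$ whose restriction to $T_j\cap\operatorname{supp}\chi_l$ extends to an element of $W(T_j)$. Its norm is the maximum of the supremum norm and the quotient norm. Let $\ka=\prod\ka_j$ and $\kb=\prod\kb_{jl}$, both taken with values in $\mathcal End\,E_0$. Define $\mathsf d:\ka\to\kb$ by $(\mathsf d\gamma)_{jl}=\gamma_j-\gamma_l$. Its kernel is $\Lambda$. On $T_j$ we have $\sum\chi_l=1$, so
\[
\gamma_j=\Pi_j\textstyle\sum_l\chi_l(\mathsf d\gamma)_{jl}+\Pi_j\sum_l\chi_l\gamma_l .
\]
The last term is a compact operator in $\gamma$, by Montel's theorem. Hence $\mathsf d$ has closed complemented range.

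Applying this to each $\mathcal Hom(F_p,F_{p'})$ separately, we obtain a splitting $\ka=\Lambda\oplus\ka'$ of $\Lambda$-bimodules and a bounded bimodule map
\[
J:\kb\to\ka'\qquad\text{with}\qquad J\mathsf d|\ka'=\operatorname{id}.
\]

\sub{6.4}{Normal frames.}
Let $E$ be a tree bundle whose cycle misses $\overline\Omega$. A \emph{normal frame} is a system of isomorphisms $e_j:E_0\to E_\alpha$ over $\overline V_j$, of class $\ka_j$, such that the cochain
\[
\theta_{jl}=e_j^{-1}e_l-1
\]
satisfies $J\theta=0$ and is $G$-conjugate to an element of a fixed small ball in $\kb$.

In normal frames every homomorphism $\phi$ of roots is given by a constant $\lambda\in\Lambda$. To see this, conjugate so that $\theta$ and $\theta'$ are small. We have $(\mathsf d\phi)_{jl}=\theta'_{jl}\phi_l-\phi_j\theta_{jl}$. Write $\phi=\lambda+\phi'$ with $\phi'\in\ka'$. Since $J(\theta'\lambda-\lambda\theta)=0$, we get $\phi'=J(\theta'\phi'-\phi'\theta)$, and so $\phi'=0$. The same computation works over any base.

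A normal frame extends to any small deformation of $E$. Indeed, extend the $e_j$ arbitrarily and correct them by $1+\gamma$ with $\gamma\in\ka'$. The implicit function theorem applies, because the derivative of $J\theta$ in $\gamma$ is close to $-\operatorname{id}$.

So normal frames modulo a common scalar form a $G$-torsor over an open substack of $\T_n$. An isomorphism that preserves them is a scalar in these frames, and its determinant bounds that scalar. By 5.5 the torsor has a Hausdorff coarse space $\widetilde Z$. It carries a holomorphic $G$-action and an equivariant holomorphic map $\theta:\widetilde Z\to\ker J$.

\sub{6.5}{Cycle functions.}
Let $V_j$ be a special set and $\Delta=\{|z_1|<\eps\}$. Use $e_j$ to glue the part of $E$ over $\Delta\times\{|z_2|<2\eps\}$ to the trivial bundle on $\Delta\times\{\eps<|z_2|\le\infty\}$. Twist by $\ko_{\PP_1}(-1)$ and push forward to $\Delta$. For a family over $Y$ this gives a perfect complex on $\Delta\times Y$.

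We restrict to the open set of $Y$ where the complex is acyclic along $|z_1|=\eps/2$. Its determinant has a canonical trivialization near this circle. Locally on $Y$, compare it with a trivialization on the disc, and call the ratio $h$. The functions
\[
\frac1{2\pi i}\oint z_1^m\,d\log h,\qquad0\le m\le k,
\]
are well defined, holomorphic and $G$-invariant. Up to sign, they are the power sums of a divisor inside the circle. By 3.1(b) this divisor is the sum of two effective divisors. One depends only on the framed root. The other is the $z_1$-projection of the part of $\cy(E)$ in the ball.

Shrink $\widetilde Z$ to the invariant open set where all these divisors are defined and have degree at most $k$. Let $\varphi$ be the tuple of all the power sums. The cochain $\theta$ determines the framed root. A cycle of degree at most $k$ in $\C^2$ is determined by $k+1$ distinct projections. Hence two points have the same $(\theta,\varphi)$ if and only if they have the same framed root and the same cycle.

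A fibre of $(\theta,\varphi)$ is therefore the bijective holomorphic image of a product of spaces $\Phi_j$. By 6.2 it is compact and connected, and $\kl$ is ample on it. Let $\Phi$ be the fibre with $\theta=0$ and cycle $\cy$. We subtract constants so that $\varphi(\Phi)=0$.

\sub{6.6}{Lemma.}
\emph{At all points of $\widetilde Z$ near $\Phi$ the root is semistable. It is polystable if and only if $\theta$ is semisimple, that is, every $\theta$-invariant direct summand of $E_0$ has a $\theta$-invariant complement.}

\begin{proof}
An invariant summand $F$ gives a subbundle $e_j(F)$ over $\Omega$, hence a saturated subsheaf of the root. Over $S'$ it is topologically isomorphic to $F$, by the map $\sum\chi_je_j$. So it has the same $c_1$ as $F$. It then has slope $\mu$, since $\omega$ is K\"ahler or $F=E_0$. This is the only use of the K\"ahler condition.

As splittings over $\Omega$ extend to $S$, it suffices to show that, near $\Phi$, every saturated subsheaf of slope $\ge\mu$ arises in this way. Take a sequence of counterexamples tending to a point of $\Phi$. By 4.3 there is a splitting $E_0=F\oplus F'$ such that, in the normal frames, the subsheaves are graphs of maps $h_j:F\to F'$ with $h\to0$ in $\ka$. Changing the frames by elements of $G$ close to $1$, we may assume that $h\in\ka'$.

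Write $\theta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ for this splitting. The graphs match on overlaps, which means that
\[
h_j-h_l=c_{jl}+d_{jl}h_l-h_ja_{jl}-h_jb_{jl}h_l .
\]
Apply $J$. Since $Jc=0$, we get $\|h\|\le C\|\theta\|\,\|h\|$. So $h=0$ and $c=0$, a contradiction.
\end{proof}

\sub{6.7}{Reduction to finite dimension.}
The space $\ker J$ is a sum of blocks $\kb_{pp'}\otimes\operatorname{Hom}(\C^{d_p},\C^{d_{p'}})$, where the $\kb_{pp'}$ are Banach spaces. Thus $\theta$ is a representation of a quiver, and its orbit lies in a finite-dimensional $G$-module. The orbit is closed if and only if $\theta$ is semisimple, and a one-parameter subgroup degenerates any $\theta$ to a semisimple one \cite{King}.

Finitely many functionals on the $\kb_{pp'}$, together with $\varphi$, cut out the compact analytic set $\Phi$ in a neighbourhood of it. They define an equivariant map $\pi:\widetilde Z\to\mathbb V$ to a finite-dimensional $G$-module. Give $\mathbb V$ a Hermitian norm invariant under a maximal compact subgroup. For a small ball $D\subset\mathbb V$, there is a small neighbourhood $Z'$ of $\Phi$ that is open and closed in $\pi^{-1}(D)$ and proper over $D$.

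For Hermitian $\xi$ the function $t\mapsto|e^{t\xi}v|^2$ is convex. So two points of an orbit in $\widetilde Z$ that lie over $D$ are joined by a path over $D$. Hence $GZ'\cap\pi^{-1}(D)=Z'$, and $GZ'$ is proper over $GD$. The set $GD$ contains the preimage $O$ of a Stein neighbourhood of $0\in\mathbb V\git G$. Put
\[
Z=GZ'\cap\pi^{-1}(O).
\]
It is open and closed in $\pi^{-1}(O)$, and 6.6 holds on all of it.

We use the following facts for a reductive group acting on a Stein space \cite{He,HH}. There is a Stein categorical quotient, whose points are the closed orbits. Closed invariant subspaces give closed subspaces of the quotient. The $G$-finite sections of a coherent $G$-sheaf are dense.

A power $\kl^m$ descends to $Z$. By 6.5 it is relatively very ample near $0$, hence over $O$ if $D$ is small. A finite-dimensional $G$-module of sections generates $\pi_*\kl^m$ at $0$, hence on $O$ after shrinking. So there is an equivariant closed embedding
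\begin{equation}\label{emb}
Z\subset O\times\PP_N,\qquad\ko(1)|Z=\kl^m .
\end{equation}

Let $Z\to Z_0\to O$ be the Stein factorization. By 6.5 the points of $Z_0$ are the fibres of $(\theta,\varphi)$. So its orbits are classified by the root and the cycle.

If $\theta$ is semisimple, the orbit in $Z_0$ is closed, being the preimage of $G\theta\times\{\varphi\}$. Conversely, $Z_0\to O$ is finite, so a degeneration of $\theta$ lifts to $Z_0$. By 6.6, the closed orbits are therefore exactly those with polystable root. Thus $q$ defines an injection
\[
\iota:Z_0\git G\to U_n .
\]

\sub{6.8}{Proposition.}
\emph{The map $\iota$ is a homeomorphism onto an open neighbourhood $V$ of $(E_0,\cy)$. A tree bundle occurs in $Z$ if and only if its closure in $\T_n$ contains a tree bundle $E'$ with polystable root and $q(E')\in V$.}

\begin{proof}
Let $\xi_i\to\xi$ in $Z_0\git G$. Choose $z_i\in Z$ over the closed orbit of $\xi_i$, with $\pi(z_i)$ of minimal length in its orbit. By Kempf--Ness theory, the minimal vectors have closed orbits and form a closed set that is proper over $\mathbb V\git G$. So the $z_i$ subconverge to a point $z$. Since $Z_0\to O$ is finite, $z$ lies over the closed orbit of $\xi$.

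The $z_i$ come from instanton trees, which subconverge by 5.3(1). By 5.3(2) and 5.4(1), their limit lies over $q(z)=\iota(\xi)$. Hence $\iota$ is continuous.

Now let a sequence in $U_n$ tend to $\iota(\xi)$. Lift it to $I_n$ and pass to a limit. By 6.5, every tree bundle with root and cycle $\iota(\xi)$ occurs in $Z$, so the limit does. The tree bundles occurring in $Z$ form an open substack. By 5.3(2), a subsequence therefore has the form $\iota(\xi_i)$ with $\xi_i\to\xi$. Hence $\iota$ is open.

The same openness gives the ``if'' part of the last assertion. The ``only if'' part holds because each orbit closure in $Z_0$ contains a closed orbit and $Z\to Z_0$ is proper.
\end{proof}

\section{The coarse moduli space}

\sub{7.1}{Theorem.}
\emph{Let $S$ be any compact complex surface with a Gauduchon metric.}

\emph{(1) The tree bundles with stable root form a separated Deligne--Mumford stack. It is corepresented by a Hausdorff complex space $M_n^*$, which contains $M^s$ as an open subspace.}

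\emph{(2) The set $I_n^*$ is open in $I_n$, and $A\mapsto E(A)$ is a homeomorphism $I_n^*\to M_n^*$.}

\emph{(3) The map $q$ from $M_n^*$ onto the irreducible part of $U_n$ is proper. In particular, if $U_n$ contains no reducible connection, then $I_n\simeq M_n^*$ is a compact complex space.}

\begin{proof}
Part (1) is 4.3 and 5.5.

(2) The map is bijective by 3.3. By 5.3(2) and 4.3, the set $I_n^*$ is open and the map is continuous.

Conversely, let $E(A_i)\to E(A)$ in $M_n^*$. Lifting to a chart and using 2.3(c), we may assume that $A_i$ lives on $X_{b_i}$, with $b_i\to0$ in a standard family of the tree $X$ of $A$. It suffices to show that every subsequence has a further subsequence converging to $A$ in this family.

By 5.3, a subsequence converges to some $A'$, possibly in another family. By 5.4(2), the isomorphisms between the two realizations of $E(A_i)$ subconverge. So the energy measures converge in $\bx$ to the pullback of the energy of $A'$. Now 5.2 gives a limit $A''$ on $X$ itself. It satisfies \eqref{stab}, because it has that energy.

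Apply 5.3(2) and 5.4(2) once more. We get $E(A'')\simeq E(A)$ over the identity of $X$. By 3.3, $A''\simeq A$.

(3) If $E_0$ is stable, then $G$ is trivial. By 6.8, $q^{-1}(V)\to V$ is then the proper map $Z\to Z_0$.
\end{proof}

\sub{7.2}{Definition} (Semistability).
Let $\omega$ be K\"ahler. Let $\T'_n$ consist of the tree bundles $E$ whose closure in $\T_n$ contains some $E'$ with polystable root. Put $q(E)=q(E')$, which is well defined by 5.4(1). By 6.8, $\T'_n$ is an open substack and $q:\T'_n\to U_n$ is continuous. Moreover, $q^{-1}(V)$ consists of the tree bundles occurring in $Z$.

We call $E\in\T_n'$ \emph{semistable} if some positive power of $\kl$ has a section, over the preimage of a neighbourhood of $q(E)$, that does not vanish at $E$. Let $\M_n$ be the open substack of semistable tree bundles.

By 6.6, semistable tree bundles have semistable roots. The proof below shows that all tree bundles with stable root are semistable. It also shows that, for a polystable root $E_0$, the condition is Mumford's semistability for the action of $\operatorname{Aut}(E_0)/\C^*$ on the projective space $\Phi$ of possible branches.

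\sub{7.3}{Theorem.}
\emph{Let $(S,\omega)$ be any compact K\"ahler surface. Then $\M_n$ is corepresented by a compact Hausdorff complex space $M_n$. Its points are the closed points of $\M_n$. It contains $M_n^*$ as an open subspace, and the complement of $M^s$ is analytic. The ringed space $(U_n,q_*\ko_{\T'_n})$ is a complex space, and $q:M_n\to U_n$ is holomorphic with a relatively ample line bundle.}

\begin{proof}
We first work over a set $V$ as in 6.8. There the ringed space $U_n$ is $Z_0\git G$. In \eqref{emb}, let $Z^{ss}$ be the intersection of $Z$ with the algebraic semistable locus of $\mathbb V\times\PP_N$. Its points are clearly semistable in the sense of 7.2.

Let $z$ be any other point of $Z$. By the Hilbert--Mumford criterion, a one-parameter subgroup drives a non-zero vector of $\ko(-1)_z$ to the zero section. The limit of $z$ lies in $Z$, over the same point of $V$. So every section as in 7.2 vanishes at $z$. Hence $Z^{ss}$ is exactly the semistable locus.

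The algebraic quotient $(\mathbb V\times\PP_N)^{ss}\git G$ is projective over $\mathbb V\git G$, and its quotient map is affine. By the facts quoted in 6.7, the categorical quotient $Z^{ss}\git G$ exists as a closed subspace of its part over $O\git G$. It is therefore Hausdorff and proper over $V$. Its points are the closed orbits in $Z^{ss}$, and a power of $\kl$ descends to a relatively ample bundle on it.

Maps from $\M_n\cap q^{-1}(V)$ to a complex space are the same as invariant maps from $Z^{ss}$. So $Z^{ss}\git G$ corepresents this stack, and the same holds over each open subset of $V$. Hence these quotients glue to a space $M_n$ corepresenting $\M_n$. It is separated and proper over the compact Hausdorff space $U_n$, so it is compact and Hausdorff. Finitely many sets $V$ cover $U_n$, so one power of $\kl$ descends globally.

Where $E_0$ is stable, $G$ is trivial and the quotient is $Z$. This gives $M_n^*\subset M_n$. Finally, $M_n\smallsetminus M^s$ is locally the image of the set where the tree has a bubble or $\theta$ has a proper non-zero invariant summand. This set is closed, analytic and invariant, so its image is analytic.
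\end{proof}

The closure of $M^s$ in $M_n$ is a union of irreducible components. It is the counterpart of the space of limit bundles in \cite{MTT}.

\sub{7.4}{Corollary.}
\emph{If $[\omega]$ is the class of an ample divisor, then $M_n$ is a projective scheme.}

\begin{proof}
Tajakka \cite{Taj} proved that the Bridgeland moduli space on the vertical wall is projective. The sheaves of finite length, and the shifts $F[1]$ of semistable sheaves of slope $\mu$, are semistable there of phase one. The points of this space are the objects $F[1]\oplus\bigoplus\ko_{x_j}$, where $F$ is a polystable bundle.

By GAGA, $\T_n$ is the analytification of an algebraic stack. By 3.1(b) and 6.6, $E\mapsto R\sigma_*E[1]$ is a holomorphic map from $\T'_n$ to Tajakka's space. Its fibres are those of $q$. So it induces an injective, hence finite, holomorphic map on $U_n$. Thus $U_n$ is projective, and by 7.3 so is $M_n$.
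\end{proof}

\section{Two examples}

\sub{8.1}{Example} (The K\"ahler hypothesis is needed in 7.3).
Let $S$ be a half Inoue surface with $b_2=1$, and take $r=2$, $\kn=K_S$ and $n=0$. Sch\"obel \cite{Sch} showed that, for every Gauduchon metric, the polystable bundles form a closed complex disc whose boundary circle consists of the split bundles. The total energy is $1/4$, so no bubbles occur. Thus $M_0^*=M^s$ is an open disc. It carries non-constant bounded holomorphic functions, so it is not the complement of an analytic subset in any compact complex space.

\sub{8.2}{Example} (Irreducibility is needed in 7.1).
Let $S=\PP_2$, $r=2$, $\kn=\ko$ and $n=2$. For $k=1$ the cone $\mathcal C$ in 6.2 is $\C^2/\pm1$, so $\Phi_1=\PP_1$. Take two distinct points $x,x'\in S$. By 3.3, the instanton trees over $(2\ko,x+x')\in U_2$ are parametrized continuously and bijectively by
\[
(\PP_1\times\PP_1)/SU(2),
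\]
which is a closed interval. So $I_2$ is not a Hausdorff complex space on which $q$ is holomorphic.

In $M_2$ the diagonal of $\PP_1\times\PP_1$ is discarded as unstable. Its complement is a single $PGL_2$-orbit and gives one point. This agrees with the trees of type (III) in \cite[Theorem 8.5]{MTT}.

\begin{thebibliography}{MMMM}

\bibitem[Bi]{Bi} {\bf Bingener J.} {\it Offenheit der Versalit\"at in der analytischen Geometrie}, Math. Z. 173 (1980), 241--281.

\bibitem[BFG]{BFG} {\bf Braverman A., Finkelberg M., Gaitsgory D.} {\it Uhlenbeck spaces via affine Lie algebras}, Progr. Math. 244 (2006), 17--135; arXiv:math/0301176.

\bibitem[B1]{B1} {\bf Buchdahl N.} {\it Hermitian--Einstein connections and stable vector bundles over compact complex surfaces}, Math. Ann. 280 (1988), 625--648.

\bibitem[B2]{B2} {\bf Buchdahl N.} {\it Blowups and gauge fields}, Pacific J. Math. 196 (2000), 69--111.

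\bibitem[BS]{BS} {\bf Buchdahl N., Schumacher G.} {\it Polystable bundles and representations of their automorphisms}, Complex Manifolds 9 (2022).

\bibitem[BTT]{BTT} {\bf Buchdahl N., Teleman A., Toma M.} {\it On the Donaldson--Uhlenbeck compactification of instanton moduli spaces on class VII surfaces}, arXiv:1701.03339.

\bibitem[C1]{C1} {\bf Chen B.} {\it A smooth compactification of the moduli space of instantons and its application}, arXiv:math/0204287.

\bibitem[C2]{C2} {\bf Chen X.} {\it Bubbling of rank two bundles over surfaces}, arXiv:2506.09614.

\bibitem[Do]{Do} {\bf Donaldson S. K.} {\it Instantons and geometric invariant theory}, Comm. Math. Phys. 93 (1984), 453--460.

\bibitem[DK]{DK} {\bf Donaldson S. K., Kronheimer P. B.} {\it The Geometry of Four-Manifolds}, Oxford, 1990.

\bibitem[Dou]{Dou} {\bf Douady A.} {\it Le probl\`eme des modules locaux pour les espaces $\C$-analytiques compacts}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 569--602.

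\bibitem[Fe]{Fe} {\bf Feehan P. M. N.} {\it Geometry of the ends of the moduli space of anti-self-dual connections}, J. Differential Geom. 42 (1995), 465--553.

\bibitem[FM]{FM} {\bf Fulton W., MacPherson R.} {\it A compactification of configuration spaces}, Ann. of Math. 139 (1994), 183--225.

\bibitem[Gr]{Gr} {\bf Grauert H.} {\it Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume}, Invent. Math. 25 (1974), 107--142.

\bibitem[HH]{HH} {\bf Hausen J., Heinzner P.} {\it Actions of compact groups on coherent sheaves}, Transform. Groups 4 (1999), 25--34.

\bibitem[He]{He} {\bf Heinzner P.} {\it Geometric invariant theory on Stein spaces}, Math. Ann. 289 (1991), 631--662.

\bibitem[JM]{JM} {\bf Jardim M., Martins R. V.} {\it The ADHM variety and perverse coherent sheaves}, arXiv:1005.0807.

\bibitem[KKO]{KKO} {\bf Kim B., Kresch A., Oh Y.-G.} {\it A compactification of the space of maps from curves}, Trans. Amer. Math. Soc. 366 (2014), 51--74; arXiv:1105.6143.

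\bibitem[Kg]{King} {\bf King A. D.} {\it Moduli of representations of finite dimensional algebras}, Quart. J. Math. 45 (1994), 515--530.

\bibitem[Ki]{Ki} {\bf Kirwan F.} {\it Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985), 41--85.

\bibitem[Li]{Li} {\bf Li J.} {\it Algebraic geometric interpretation of Donaldson's polynomial invariants}, J. Differential Geom. 37 (1993), 417--466.

\bibitem[LT]{LT} {\bf L\"ubke M., Teleman A.} {\it The Kobayashi--Hitchin Correspondence}, World Scientific, 1995.

\bibitem[MTT]{MTT} {\bf Markushevich D., Tikhomirov A. S., Trautmann G.} {\it Bubble tree compactification of moduli spaces of vector bundles on surfaces}, arXiv:1110.6525.

\bibitem[Sch]{Sch} {\bf Sch\"obel K.} {\it Moduli spaces of $PU(2)$-instantons on minimal class VII surfaces with $b_2=1$}, arXiv:0705.3349.

\bibitem[Taj]{Taj} {\bf Tajakka T.} {\it Uhlenbeck compactification as a Bridgeland moduli space}, arXiv:2007.12237.

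\bibitem[Ta]{Ta} {\bf Taubes C. H.} {\it A framework for Morse theory for the Yang--Mills functional}, Invent. Math. 94 (1988), 327--402.

\bibitem[Ti]{Ti} {\bf Timofeeva N. V.} {\it On a new compactification of moduli of vector bundles on a surface, III: Functorial approach}, arXiv:0911.1542.

\bibitem[Tr]{Tr} {\bf Trautmann G.} {\it A Kirwan blow-up and trees of vector bundles}, arXiv:1611.02128.

\bibitem[Zh]{Zh} {\bf Zhou K.} {\it Algebraic limits of Hermitian--Yang--Mills connections on K\"ahler surfaces}, arXiv:2610.01221.

\end{thebibliography}
\end{document}
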